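\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent\textbf{Proof.}}{\hfill$\blacksquare$\bigskip}

\newcommand{\items}{\mathcal{M}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title{From fractional allocations to allocations, \\ with subadditive valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A fractional allocation gives each of $n$ agents a random bundle of indivisible items, using every item at most once in expectation. With additive valuations, it can be rounded so that every agent keeps her expected value up to one item. We show that with subadditive valuations this fails even if a constant factor is lost. The loss can be $\Omega(\alpha(n))$, where $\alpha$ is the inverse Ackermann function. It remains unbounded when items are arbitrarily small and any constant number of copies of each item may be used. We also show that the loss is always $O(\log\log n)$, and that it is constant for XOS valuations. Consequently, the maximin share guarantee known for graphical instances has no constant factor analog for hypergraphs, and the configuration LP of the restricted Santa Claus problem has integrality gap $O(\log\log n)$ for subadditive valuations and $O(1)$ for XOS valuations.
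\end{abstract}

\section{Introduction}

A finite set $\items$ of indivisible items is to be divided among $n$ agents. The valuation $v_i$ of agent $i$ is a monotone set function with $v_i(\emptyset)=0$. It is \emph{subadditive} if $v_i(S\cup T)\le v_i(S)+v_i(T)$ for all $S,T$. It is \emph{XOS} if it is a maximum of nonnegative additive functions, which is a special case. A \emph{$d$-multi-allocation} is a list of bundles $A_1,\ldots,A_n$ in which no item appears more than $d$ times. An \emph{allocation} is a 1-multi-allocation.

A \emph{fractional allocation} is a list of random bundles $P_1,\ldots,P_n$, with \emph{marginals} $x_i(e)=\Pr[e\in P_i]$, whose \emph{load} $\max_e\sum_i x_i(e)$ is at most~1. These are the feasible solutions of the configuration LP. Every lottery over allocations gives one. We write $V_i=\E[v_i(P_i)]$, and we let $\delta_i$ be the largest value $v_i(e)$ of an item with $x_i(e)>0$.

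We ask whether a fractional allocation can be replaced by a single allocation that is about as good for \emph{every} agent. A loss of $\delta_i$ cannot be avoided, as is seen from many agents who share one item. Accordingly, let $g(n)$ be the least $g\ge1$ such that for every fractional allocation among at most $n$ agents with subadditive valuations, some allocation satisfies
\begin{equation}\label{eq:goal}
v_i(A_i)\ \ge\ \frac{V_i}{g}-\delta_i\qquad\text{for every agent } i.
\end{equation}
Our main result is that $g(n)$ is unbounded, but grows very slowly. Here $\alpha$ is the inverse Ackermann function (see Section~\ref{sec:size}), and in asymptotic bounds we assume $n\ge4$.

\begin{theorem}\label{thm:main}
For subadditive valuations,
$$\Omega(\alpha(n))\ \le\ g(n)\ \le\ O(\log\log n).$$
For XOS valuations, (\ref{eq:goal}) can always be achieved with $g=34$.
\end{theorem}

For additive valuations, classical rounding gives $g=1$~\cite{LST90,BD05}. For submodular valuations, a constant follows from the rounding of multilinear extensions in~\cite{CKKM24}. For subadditive valuations a constant would have been a natural guess. Only a constant factor is lost if one wishes to preserve the sum of the values, or the value of each agent in expectation~\cite{Fei09}. Moreover, Feige proved the following theorem, which we use several times.

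\begin{theorem}[\cite{Fei25}]\label{thm:feige}
Suppose that valuations are subadditive, that $d\ge2$ is a power of~2, and that $A_1,\ldots,A_n$ is a $d$-multi-allocation in which no item of $A_i$ is worth more than $\delta_i$ to agent $i$. Then there are disjoint sets $A'_i\subseteq A_i$ with $v_i(A'_i)\ge \frac1d v_i(A_i)-\frac{d-1}{d}\delta_i$ for all $i$.
\end{theorem}

This is (\ref{eq:goal}) with $g=1$, for the fractional allocation in which $P_i$ equals $A_i$ with probability $\frac1d$ and is empty otherwise. In view of Theorem~\ref{thm:feige}, what remains to be understood is the passage from general fractional allocations to multi-allocations. We prove both bounds of Theorem~\ref{thm:main} in that form.

\begin{theorem}\label{thm:negative}
For all positive integers $k,d,r$ there is $K$ such that for every integer $t\ge K$, some instance with subadditive valuations has the following properties.
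\begin{enumerate}
\item Every agent has $t$ disjoint bundles, each of value at least $k+1$, and has no value for items outside them.
\item Every item is in the bundles of at most $t/r$ agents, and its value to each of them is at most $(k+1)K/t$.
\item Every $d$-multi-allocation leaves some agent with value at most~1.
\end{enumerate}
\end{theorem}

In this instance, letting each agent draw one of her $t$ bundles uniformly gives a fractional allocation of load at most $\frac1r$. Thus the loss is unbounded even with small load, small items and extra copies, all at the same time.

\begin{theorem}\label{thm:positive}
Consider a fractional allocation among $n$ agents with subadditive valuations, in which $v_i(P_i)\ge\tau_i$ with probability~1. Then there is an $O(\log\log n)$-multi-allocation with $v_i(A_i)\ge\tau_i/10$ for all $i$, where $A_i$ contains only items with $x_i(e)>0$.
\end{theorem}

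\subsection{Applications to fair allocations}

The maximin share $MMS(\items,v_i,t)$ is the largest $\tau$ such that $\items$ can be split into $t$ parts, each worth at least $\tau$ under $v_i$. An instance has \emph{rank} at most $R$ if no item has positive value for more than $R$ agents. Such an instance is a hypergraph whose vertices are agents and whose edges are items. In rank~2, every subadditive agent can be given $\frac12 MMS(\items,v_i,2)$, however many agents there are~\cite{Fei25}. One may hope that in general the share that can be promised is governed by the rank, and not by $n$. We show that this is true for XOS valuations and false for subadditive ones.

For the positive side, we use the fact that a little slack in the load removes the term $\delta_i$.

\begin{lemma}\label{lem:slack}
Suppose that a fractional allocation has load at most $\frac13$, and that $v_i(P_i)\ge\tau_i$ with probability~1. Then some allocation gives every agent $i$ value at least $\tau_i/(4g)$, where $g=g(n)$ for subadditive valuations and $g=34$ for XOS valuations.
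\end{lemma}

\begin{corollary}\label{cor:hypergraph}
In instances of rank at most $R$, every agent can be given $\rho\cdot MMS(\items,v_i,3R)$, with $\rho=\frac1{136}$ for XOS valuations and $\rho=\Omega(\frac1{\log\log n})$ for subadditive valuations. There are no constants $\rho>0$ and $r$ such that $\rho\cdot MMS(\items,v_i,rR)$ can be guaranteed for all $R$ and all subadditive instances of rank at most $R$.
\end{corollary}

\begin{proof}
Let $P_i$ be a uniformly random part of a partition that attains $MMS(\items,v_i,3R)$, with the items of value~0 removed. By subadditivity the removal does not change the value. The load is at most $\frac13$, so Lemma~\ref{lem:slack} applies. For the last statement, use Theorem~\ref{thm:negative} with $k\ge1/\rho$, $d=1$, $R=K$ and $t=rR$.
\end{proof}

Our second application is to the \emph{restricted Santa Claus problem}. There is one valuation $v$, agent $i$ is eligible for a set $\Gamma_i$ of items, and $v_i(S)=v(S\cap\Gamma_i)$. The objective is to maximize $\min_i v_i(A_i)$. The value of the configuration LP is the largest $\tau$ for which some fractional allocation has $v_i(P_i)\ge\tau$ with probability~1 for all $i$. No assumption is made on the values of single items.

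\begin{corollary}\label{cor:santa}
The configuration LP of the restricted Santa Claus problem has integrality gap $O(\log\log n)$ if $v$ is subadditive, and at most $136$ if $v$ is XOS.
\end{corollary}

Finally, let $\rho_{SA}$ be the fraction of $MMS(\items,v_i,n)$ that can be guaranteed to $n$ subadditive agents. We prove no new bound on $\rho_{SA}$, because in Theorem~\ref{thm:negative} the number of agents is much larger than $t$. The theorem does limit the ways in which a constant bound on $\rho_{SA}$ can be proved. It is not enough to use the fact that the MMS partitions form a fractional allocation with small items.

\subsection{Related work}

Seddighin and Seddighin~\cite{SS25} constructed $O(\log\log n)$-multi-allocations in which every subadditive agent gets half of her MMS. Li and Sun~\cite{LS26} reduced the number of copies to $O(\log^*n)$, which by Theorem~\ref{thm:feige} gives $\rho_{SA}=\Omega(1/\log^*n)$. Both works proceed in rounds, and use the fact that when few agents remain, the load on \emph{every} item is small. General fractional allocations lack this property, since the agents that remain may be exactly those who compete with each other. For them, independent repetitions of the rounding of~\cite{Fei09}, followed by Theorem~\ref{thm:feige}, give $g(n)=O(\log n)$. We know of no earlier unbounded lower bound on $g(n)$. For other objectives, constant factors are known for subadditive valuations. These include welfare~\cite{Fei09}, Nash welfare with equal weights~\cite{DLRV24}, and prophet inequalities~\cite{CC23}.

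For the unrestricted Santa Claus problem, the configuration LP has integrality gap $\Omega(\sqrt n)$ already for additive valuations~\cite{BS06}. Chen, Feng, Hu, Li and Zhang~\cite{CFHLZ26} proved a matching $O(\sqrt n)$ bound for subadditive valuations. That gap is caused by large items, and so it does not bear on $g(n)$. In the restricted case the gap is constant for additive valuations~\cite{Fei08}, and Bamas, Garg and Rohwedder~\cite{BGR21} gave an $O(\log\log|\items|)$ approximation for submodular valuations.

Our upper bound builds on several earlier ideas. Comparing an agent's real competitors with independent copies of them underlies~\cite{Fei09,CC23}. Doubly exponentially decreasing marginals were used for subadditive valuations by D\"utting, Kesselheim and Lucier~\cite{DKL20}. Weighted hypergraph matching and the local lemma were used in~\cite{BGR21}, and our Lemma~\ref{lem:local} is close in spirit to the partial resampling framework of Harris and Srinivasan~\cite{HS19}. In the lower bound, defining valuations by set cover is standard, and the double induction resembles the one used for Davenport--Schinzel sequences~\cite{HS86}.

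\section{Proofs}

We begin with the lower bound. Section~\ref{sec:example} gives the basic example, Section~\ref{sec:construction} proves Theorem~\ref{thm:negative}, and Section~\ref{sec:size} bounds the number of agents. We then turn to the upper bounds. Section~\ref{sec:tools} has three elementary lemmas. Section~\ref{sec:local} treats agents who can afford to lose a small part of a bundle, and this settles the XOS case. Section~\ref{sec:sparse} treats the other agents. The parts are combined in Section~\ref{sec:combine}, and Section~\ref{sec:large} proves Lemma~\ref{lem:slack} and Corollary~\ref{cor:santa}.

\subsection{A first example}\label{sec:example}

Fix $r\ge2$ and let $t=r^2$. For each $c\in[t]^r$ there is a \emph{cell} of $r$ items, and a small agent who needs any one item of that cell. There are also $r$ large agents. The $j$th bundle of large agent $i$ is the union of the cells with $c_i=j$. A large agent is satisfied if she gets an entire cell, or if she gets an item from every cell of one of her bundles.

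However such a bundle is split in two, one of the parts satisfies the agent. So if she values a set by the least number of unsatisfying sets that cover it, each of her bundles is worth at least~3. Uniformly random choices of bundles and of items give load $\frac2r$.

Yet the agents cannot all be satisfied. The small agents prevent a large agent from getting an entire cell. Hence each large agent $i$ must touch all cells of some bundle $j_i$. The cell $(j_1,\ldots,j_r)$ must then supply $r+1$ items.

The example has an inner part, the cell, which cannot be handed over whole. It also has an outer part, the grid, which forces a multiplicity greater than a cell can bear. The general construction builds both parts recursively.

\subsection{Substituting one system into another}\label{sec:construction}

Fix $t$. A \emph{system} consists of a nonempty set $\items$ of items and a set of agents. Agent $i$ has $t$ disjoint \emph{base bundles}, all of the same size $s_i\ge t$. Their union is her \emph{territory}, and her \emph{weight} is $s_i/|\items|$. She also has a family of \emph{bad} sets. The empty set is bad, subsets of bad sets are bad, and whether a set is bad depends only on its intersection with her territory. The \emph{rank} of the system is the largest number of territories that contain one item.

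\begin{definition}
A system is a \emph{$(k,d,\eta)$-system} if both of the following hold.
\begin{itemize}
\item[(A)] For every agent, any $k$ of her bad sets leave uncovered at least an $\eta$ fraction of each of her base bundles.
\item[(B)] In every $d$-multi-allocation, the agents who receive bad sets have total weight at least $\eta$.
\end{itemize}
\end{definition}

We allow $d=0$, in which case all agents receive empty sets. For $k,r\ge1$ and $d\ge0$, define $K(k,d,r)$ as follows. The base cases are
$$K(1,d,r)=4\bigl(2r(d+1)\bigr)^{d+1},\qquad K(k,0,r)=4r\quad(k\ge2).$$
For $k\ge2$ and $d\ge1$, let $K(k,d,r)=16k^2dK_1^2K_2^2$, where
\begin{equation}\label{eq:recursion}
K_1=K(k,d-1,2r),\qquad K_2=K(k-1,\,4k^2dK_1^2,\,2r).
\end{equation}

\begin{lemma}\label{lem:system}
For every $t\ge K=K(k,d,r)$ there is a $(k,d,1/K)$-system of rank at most $t/r$, with at most $t^{t/r}$ items.
\end{lemma}

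\begin{proof}
We use induction on $k$, and for fixed $k$ induction on $d$, for all $r$ at once.

\medskip\noindent\emph{Base cases.} In both cases $t\ge4r$. Take $N=\lfloor t/r\rfloor\ge\frac{3t}{4r}$ agents, and let $\items=[t]^N$. The base bundles of agent $i$ are the sets $\{e:e_i=j\}$ for $j\in[t]$. They have size $t^{N-1}\ge t$, and every agent has weight $\frac1t$.

If $k\ge2$ and $d=0$, let only the empty set be bad. Then (A) is trivial, and (B) holds because the total weight is $N/t\ge\frac1{4r}$.

If $k=1$, put $\eta=1/K\le\frac1{4r}$. Call a set bad for $i$ if it misses at least an $\eta$ fraction of each of her base bundles. This gives (A). Suppose that a $d$-multi-allocation violates (B). Then the number $a$ of agents whose sets are not bad satisfies $a\ge N-\eta t\ge\frac t{2r}\ge d+1$. Each of them has a base bundle of which she misses less than an $\eta$ fraction. The fraction of items that lie in exactly $d+1$ of these $a$ bundles is
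$$\binom a{d+1}t^{-(d+1)}\Bigl(1-\frac1t\Bigr)^{a-d-1}\ \ge\ \frac14\Bigl(\frac a{(d+1)t}\Bigr)^{d+1}\ \ge\ \eta,$$
where we used $a\le t$. Each such item is missed by one of the $d+1$ agents in whose bundles it lies. But the items that the $a$ agents miss from their bundles make up less than an $a\eta/t\le\eta$ fraction of $\items$, a contradiction.

\medskip\noindent\emph{The substitution.} Let $k\ge2$ and $d\ge1$, and set
$$\eta_1=\frac1{K_1},\qquad\eta_2=\frac1{K_2},\qquad\zeta=\frac{\eta_1^2}{4k},\qquad\theta=\frac\zeta k.$$
Note that $d/\theta=4k^2dK_1^2$ and $t\ge\max(K_1,K_2)$. By induction there is an \emph{inner} $(k,d-1,\eta_1)$-system $I$ and an \emph{outer} $(k-1,d/\theta,\eta_2)$-system $O$. Each has rank at most $\frac t{2r}$ and at most $t^{t/(2r)}$ items.

The new set of items is $\items_O\times\items_I$. For $c\in\items_O$, the set $\{c\}\times\items_I$ is the \emph{cell} $c$. For a set $S$ of new items, let $f_S(c)$ be the fraction of cell $c$ that lies in $S$. There are two kinds of agents. In describing them, $s_i$ denotes the size of a base bundle in $I$ or in $O$.

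\begin{itemize}
\item Every cell has its own copy of the agents of $I$, with their base bundles in that cell. A set is bad for such an \emph{inner} agent $i$ if its part in her cell can be made bad in $I$ by deleting at most $\eta_1s_i/(2k)$ items. Her weight is her weight in $I$ divided by $|\items_O|$.
\item Every agent $i$ of $O$ becomes an \emph{outer} agent, with each base bundle $P$ replaced by $P\times\items_I$. Her weight is unchanged. A set $S$ is bad for her if
\begin{itemize}
\item[(i)] the set $\{c:f_S(c)>\theta\}$ is bad for her in $O$, and
\item[(ii)] at most $\eta_2s_i/2$ cells of her territory have $f_S(c)>1-\zeta$.
\end{itemize}
\end{itemize}

This is a system of rank at most $t/r$, with at most $t^{t/r}$ items. We verify (A) and (B) with $1/K=\eta_1^2\eta_2^2/(16k^2d)$.

\medskip\noindent\emph{Property (A).} For an inner agent, $k$ bad sets leave uncovered at least $\eta_1s_i-k\cdot\eta_1s_i/(2k)$ items of a base bundle. This is a fraction $\eta_1/2\ge1/K$.

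Let $S_1,\ldots,S_k$ be bad for an outer agent $i$, and let $P$ be one of her base bundles in $O$. By (i) and by property (A) of $O$, at least $\eta_2s_i$ cells $c\in P$ have $f_{S_j}(c)\le\theta$ for all $j\le k-1$. By (ii), at least $\eta_2s_i/2$ of these cells also have $f_{S_k}(c)\le1-\zeta$. In each of them the uncovered fraction is at least $\zeta-(k-1)\theta=\theta$. So the uncovered fraction of $P\times\items_I$ is at least $\eta_2\theta/2\ge1/K$.

\medskip\noindent\emph{Property (B).} Fix a $d$-multi-allocation $A$. Call a cell $c$ \emph{occupied} if $f_{A_i}(c)>1-\zeta$ for some outer agent $i$.

We claim that in an occupied cell, the inner agents with bad sets have weight at least $\eta_1/2$, measured in $I$. Less than a $\zeta$ fraction of the items of the cell are held by $d$ inner agents. Take each such item away from one of its holders. The result is a $(d-1)$-multi-allocation of $I$, so agents of weight at least $\eta_1$ now hold sets that are bad in $I$. The agents $i$ who lost more than $\eta_1s_i/(2k)$ items have weight at most $2k\zeta/\eta_1=\eta_1/2$. Every other agent who now holds a set that is bad in $I$ originally held a set that is bad in the new system. This proves the claim.

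In every cell, $\sum_if_{A_i}(c)\le d$. Hence the sets $\{c:f_{A_i}(c)>\theta\}$ of the outer agents form a $(d/\theta)$-multi-allocation of $O$. By property (B) of $O$, the outer agents whose sets satisfy (i) have weight at least $\eta_2$. If those among them who also satisfy (ii) have weight at least $\eta_2/2\ge1/K$, we are done.

Otherwise, the outer agents who violate (ii) have weight at least $\eta_2/2$, so their sizes $s_i$ sum to at least $\eta_2|\items_O|/2$. There are then at least $\eta_2^2|\items_O|/4$ pairs $(i,c)$ with $i$ outer and $f_{A_i}(c)>1-\zeta$. A cell is in at most $2d$ such pairs, since $\zeta\le\frac12$. So at least an $\eta_2^2/(8d)$ fraction of the cells are occupied. By the claim, the inner agents with bad sets have total weight at least $\eta_1\eta_2^2/(16d)\ge1/K$.
\end{proof}

We now prove Theorem~\ref{thm:negative}.

\medskip
\begin{proof}
Take the system of Lemma~\ref{lem:system}. Let $v_i(S)$ be the least cost of covering the part of $S$ that lies in the territory of $i$, where a bad set costs~1 and a single item costs $(k+1)K/t$. This function is normalized, monotone and subadditive, and the second property holds.

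A cover of a base bundle either uses $k+1$ bad sets, or by (A) uses at least $s_i/K\ge t/K$ single items. In both cases it costs at least $k+1$. Finally, by (B), every $d$-multi-allocation gives some agent a bad set, and a bad set has value at most~1.
\end{proof}

\subsection{The size of the construction}\label{sec:size}

Write $F^{(j)}$ for the $j$-fold iterate of $F$. Let $F_1(x)=2^x$ and $F_{j+1}(x)=F_j^{(x)}(x)$, and let $\alpha(n)=\min\{j:F_j(j)\ge n\}$. This is one of the usual definitions of the inverse Ackermann function.

\begin{proposition}\label{pro:growth}
If $x\ge\max(k,d,r,32)$, then $K(k,d,r)\le F_{2k}(x)$.
\end{proposition}

\begin{proof}
For $k=1$ we have $K(1,d,r)\le2^{2^x}\le F_2(x)$. Let $k\ge2$, and assume the bound for $k-1$. Put $F=F_{2k-2}$, and note that $F(z)\ge2^z\ge z^5$ for $z\ge32$. For $0\le j\le d$ let $y_j=K(k,j,2^{d-j}r)$. We show that
\begin{equation}\label{eq:iterate}
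y_j\le F^{(3j+2)}(x).
\end{equation}
First, $y_0\le4x2^x\le F^{(2)}(x)$. Next, suppose that $y_{j-1}\le z=F^{(3j-1)}(x)$. Then $16k^2jy_{j-1}^2\le z^5$ and $2^{d-j+1}r\le z$. By (\ref{eq:recursion}) and the bound for $k-1$,
$$y_j\le z^5F(z^5)^2\le F(z^5)^3\le F^{(3)}(z).$$
This proves (\ref{eq:iterate}). Hence $K(k,d,r)=y_d\le F^{(4x)}(x)\le F_{2k-1}^{(4)}(x)\le F_{2k}(x)$.
\end{proof}

To get the lower bound of Theorem~\ref{thm:main}, let $k\ge32$, $d=r=1$ and $t=(k+1)K$. In the instance of Theorem~\ref{thm:negative} we have $V_i\ge k+1$ and $\delta_i\le1$, and every allocation gives some agent value at most~1. So (\ref{eq:goal}) requires $g\ge\frac{k+1}2$.

Each territory has at least $t^2$ items, and each item is in at most $t$ territories, so there are at most $|\items|\le t^t$ agents. With $u=F_{2k}(k)$ we have $t\le u^2$, and therefore $t^t\le2^{u^4}\le F_{2k}^{(3)}(k)\le F_{2k+1}(2k+1)$. Thus $g(n)\ge\frac{k+1}2$ whenever $\alpha(n)>2k+1$, which gives $g(n)\ge\frac14\alpha(n)-O(1)$.

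\subsection{Splitting, duality and ordering}\label{sec:tools}

The first lemma is the usual bag filling argument (see~\cite{DLRV24,Fei26}).

\begin{lemma}\label{lem:split}
Let $\tau>0$ and $\ell\ge1$ satisfy $V_i\ge(\ell+1)\tau+\ell\delta_i$. Then agent $i$ has a random bundle that always has value at least $\tau$, with marginals at most $x_i/\ell$.
\end{lemma}

\begin{proof}
From each possible bundle $P$, repeatedly remove a minimal subset of value at least $\tau$, and let $N(P)$ be the number of pieces removed. Each piece is worth at most $\tau+\delta_i$, and the remainder is worth less than $\tau$. So $v_i(P)\le N(P)(\tau+\delta_i)+\tau$, and $\E[N(P_i)]\ge\ell$. Choose each piece of $P$ with probability $\Pr[P_i=P]/\E[N(P_i)]$.
\end{proof}

\begin{lemma}\label{lem:duality}
Let $\mathcal S$ be a family of subsets of a finite nonempty set $U$, and let $b(u)>0$ for $u\in U$. Suppose that no random member $S$ of $\mathcal S$ has $\Pr[u\in S]\le b(u)$ for all $u$. Then there is a probability vector $\pi$ on $U$ such that $\sum_{u\in S}\pi(u)/b(u)>1$ for all $S\in\mathcal S$.
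\end{lemma}

\begin{proof}
We may assume that $\mathcal S$ is nonempty. Consider the zero-sum game in which one player picks $S\in\mathcal S$, the other picks $u\in U$, and the first pays $1/b(u)$ if $u\in S$. By assumption its value exceeds~1. Let $\pi$ be an optimal strategy of the second player.
\end{proof}

In the next lemma, $\pi_i$ describes which items matter to agent $i$, and $\langle\pi_i,x_j\rangle=\sum_e\pi_i(e)x_j(e)$ measures the harm that $j$ does to $i$. The load bounds the harm that an agent \emph{suffers}. With a suitable order, it also bounds the harm that she \emph{does} to later agents.

\begin{lemma}\label{lem:order}
Suppose that the load is at most $\varepsilon$, and that each agent $i$ has a probability vector $\pi_i$ on $\items$. Then the agents can be numbered so that $\sum_{i>j}\langle\pi_i,x_j\rangle\le\varepsilon$ for every $j$.
\end{lemma}

\begin{proof}
Every set $S$ of agents satisfies $\sum_{j\in S}\sum_{i\in S}\langle\pi_i,x_j\rangle\le\varepsilon|S|$. So some $j\in S$ has $\sum_{i\in S}\langle\pi_i,x_j\rangle\le\varepsilon$. Put such an agent first, and continue with the others.
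\end{proof}

\subsection{Agents who can afford a small loss}\label{sec:local}

\begin{lemma}\label{lem:local}
Suppose that the load is at most $\varepsilon$. For every agent $i$ and every possible value $P$ of $P_i$, let $\lambda_{i,P}$ be a nonnegative additive function supported on $P$, where $\E[\lambda_{i,P_i}(P_i)]=1$. Let $d\ge1$ be an integer, and let $q>0$ satisfy
$$q\ \ge\ \frac{2(d+1)(2\varepsilon)^d}{d!}.$$
Then one can fix a possible value for each $P_i$, and a $d$-multi-allocation with $A_i\subseteq P_i$, so that $\lambda_{i,P_i}(P_i\setminus A_i)<q$ for all $i$.
\end{lemma}

\begin{proof}
Number the agents by Lemma~\ref{lem:order}, with $\pi_i(e)=\E[\lambda_{i,P_i}(e)]$. Draw the bundles independently. Let $A_i$ consist of the items of $P_i$ that are in fewer than $d$ earlier bundles. This is always a $d$-multi-allocation.

For a set $J$ of $d+1$ agents with $\max J=i$, put $X_J=\frac1q\lambda_{i,P_i}(\bigcap_{j\in J}P_j)$. For a set $S$ of agents and $i\in S$, put
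$$L_i^S=\sum_{J\subseteq S,\ \max J=i}X_J,\qquad W_S=\prod_{i\in S}\max(0,1-L_i^S),\qquad Z_S=\E[W_S].$$
Since $\lambda_{i,P_i}(P_i\setminus A_i)\le qL_i^{[n]}$, it suffices to show that $Z_{[n]}>0$.

If $\max J=i$, then $\E[X_J]=\frac1q\sum_e\pi_i(e)\prod_{j\in J\setminus\{i\}}x_j(e)$. Fix an agent $j$. Summing separately over the sets $J$ in which $j$ is last and over the other sets that contain $j$, we get
\begin{equation}\label{eq:degree}
\sum_{J\ni j}\E[X_J]\le\frac1q\Bigl(\frac{\varepsilon^d}{d!}+\frac{\varepsilon^{d-1}}{(d-1)!}\sum_{i>j}\langle\pi_i,x_j\rangle\Bigr)\le\frac{(d+1)\varepsilon^d}{q\,d!}\le2^{-d-1}.
\end{equation}

As in the proof of the local lemma, we show by induction on $|S|$ that $Z_S\ge\frac12Z_{S'}$ whenever $j\in S$ and $S'=S\setminus\{j\}$. Since $Z_\emptyset=1$, this will complete the proof.

Let $u_i=\max(0,1-L_i^{S'})$ for $i\in S'$, and let $u_j=1$. Let $\Delta_i$ be the sum of $X_J$ over the sets $J\subseteq S$ with $j\in J$ and $\max J=i$. The factor of $W_S$ that belongs to $i$ is nonnegative, and lies between $u_i-\Delta_i$ and $u_i$. Therefore
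$$W_S\ \ge\ W_{S'}-\sum_{i\in S}\Delta_i\prod_{i'\in S\setminus\{i\}}u_{i'}\ \ge\ W_{S'}-\sum_{J:\ j\in J\subseteq S}X_JW_{S\setminus J}.$$
The second inequality holds because all factors are at most~1, and deleting agents can only increase the remaining factors. The variables $X_J$ and $W_{S\setminus J}$ are independent, and $Z_{S\setminus J}\le2^dZ_{S'}$ by the induction hypothesis. Taking expectations and using (\ref{eq:degree}) gives $Z_S\ge\frac12Z_{S'}$.
\end{proof}

\begin{corollary}\label{cor:xos}
Suppose that valuations are XOS, that the load is at most $\varepsilon$, and that $v_i(P_i)\ge\tau_i>0$ always. Then some allocation gives every agent $i$ value at least $(1-8\varepsilon)\tau_i$.
\end{corollary}

\begin{proof}
For each $P$, take an additive function supported on $P$ that is dominated by $v_i$ and has total value $v_i(P)$. Divide it by $v_i(P)$ to get $\lambda_{i,P}$. Apply Lemma~\ref{lem:local} with $d=1$ and $q=8\varepsilon$.
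\end{proof}

The XOS part of Theorem~\ref{thm:main} follows. Agents with $V_i\le16\delta_i$ need nothing. For the others, apply Lemma~\ref{lem:split} with $\ell=16$ and $\tau_i=(V_i-16\delta_i)/17$. Corollary~\ref{cor:xos} then gives them value at least $\tau_i/2\ge V_i/34-\delta_i$.

\subsection{Agents with sparse valuable bundles}\label{sec:sparse}

A subadditive agent may be unable to afford even a very small loss. By duality, she then has valuable random bundles with very small marginals. We first recall what is known when the load is below $\frac1n$. The following is the rounding of~\cite{Fei09}, in the amplified form used for maximin shares in~\cite{SS25}. For completeness we give a proof by bids, in the manner of~\cite{CC23,MNP26}.

\begin{lemma}\label{lem:tiny}
Suppose that there are at most $n$ subadditive agents, that the load is at most $\frac1{2n}$, and that $v_i(P_i)\ge\tau_i$ always. Then some allocation gives every agent $i$ value at least $\tau_i/2$.
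\end{lemma}

\begin{proof}
A bid is a vector of nonnegative integers indexed by $\items$. Given independent random bids $\beta_j$, define a new random bid for agent $i$ as follows. She draws $P_i$, and independently draws $n$ independent copies $p^1,\ldots,p^n$ of the vector $\max_{j\ne i}\beta_j$ (an empty maximum is~0). She bids $1+\max_lp^l(e)$ on each $e\in P_i$, and~0 elsewhere.

Start from zero bids and iterate. The operation is monotone, so the distributions increase in the stochastic order. It preserves the inequalities $\sum_i\E[\beta_i(e)]\le\frac1n$, because $\frac1{2n}(1+n\cdot\frac1n)=\frac1n$. Hence the distributions converge in total variation, and their limits are a fixed point of the operation.

Draw independent bids from this fixed point, and give each item to the agent, if any, who bids more than all others. Let $p^0=\max_{j\ne i}\beta_j$ be the bids that $i$ really faces. Then $p^0,\ldots,p^n$ are independent, identically distributed, and independent of $P_i$. Let $L_l$ be the set of items of $P_i$ on which $p^l$ is the unique maximum among these $n+1$ vectors. Agent $i$ receives $P_i\setminus L_0$.

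The sets $L_l$ are disjoint, so any two of the sets $P_i\setminus L_l$ cover $P_i$. By subadditivity, at most one of them has value below $\tau_i/2$. By symmetry, agent $i$ fails with probability at most $\frac1{n+1}$, and so with positive probability no agent fails.
\end{proof}

The next lemma bridges the range between load about $\frac1{\log n}$ and load about $\frac1n$. Fix a fractional allocation. Say that agent $i$ is \emph{$(\tau,p)$-sparse} if she has a random bundle that always has value at least $\tau$, with marginals at most $p\,x_i$. Set
$$q=\frac1{16(\ln n+3)},\qquad H=\lceil\log_2\log_2(2n)\rceil.$$

\begin{lemma}\label{lem:middle}
The agents who are $(\frac12,q)$-sparse but not $(\frac15,\frac1{2n})$-sparse have an $H$-multi-allocation in which each of them gets value at least $\frac1{10}$, from items with $x_i(e)>0$.
\end{lemma}

\begin{proof}
We allocate disjoint subsets of $U=\items\times[H]$, where the value of a subset is the value of its projection to $\items$. Let $b_h=2^{1-2^h}$. Then $2b_1=1$, $2b_{h}=b_{h-1}^2$ for $h>1$, and $b_H\le\frac1n$.

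Call $T\subseteq U$ \emph{harmless} to agent $i$ if there is a random set $S\subseteq U\setminus T$ such that $v_i(S)\ge\frac1{10}$ always, and
\begin{equation}\label{eq:harmless}
\Pr[(e,h)\in S]\le8q\,b_h\,x_i(e)\qquad\text{for all }(e,h)\in U.
\end{equation}
Otherwise call $T$ \emph{harmful}. We first show that harmful sets can be recognized by a linear test, and then allocate greedily.

\medskip\noindent\emph{Harmful sets are costly.} We claim that no random harmful set $T$ has $\Pr[(e,h)\in T]\le b_h$ for all $(e,h)$. Suppose otherwise, and take three independent copies $T^1,T^2,T^3$. Independently, draw a bundle $Q$ that witnesses $(\frac12,q)$-sparsity. Define
$$S^1=\bigl\{(e,h)\notin T^1:\ e\in Q,\text{ and either }h=1\text{ or }(e,h-1)\in T^2\cap T^3\bigr\},$$
and define $S^2$ and $S^3$ symmetrically. Let $Y$ be the set of items $e\in Q$ with $(e,H)\in T^1\cap T^2\cap T^3$.

Every $e\in Q\setminus Y$ is in the projection of some $S^l$. Indeed, take the least $h$ for which $(e,h)$ is missing from some $T^l$. Then $(e,h)\in S^l$. By subadditivity,
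$$v_i(S^1)+v_i(S^2)+v_i(S^3)+v_i(Y)\ge\tfrac12.$$
The marginals of $Y$ are at most $qb_H^3x_i\le x_i/(8n)$. If the event $v_i(Y)\ge\frac15$ had probability at least $\frac14$, conditioning on it would show that $i$ is $(\frac15,\frac1{2n})$-sparse. So with probability at least $\frac34$, some $S^l$ has value at least $\frac1{10}$. By symmetry, $\Pr[v_i(S^1)\ge\frac1{10}]\ge\frac14$.

Fix a value $T$ of $T^1$ for which this probability is still at least $\frac14$. Given $T^1=T$, the set $S^1$ avoids $T$, and it contains $(e,h)$ with probability at most $2qb_hx_i(e)$. Conditioning also on $v_i(S^1)\ge\frac1{10}$ gives (\ref{eq:harmless}). So $T$ is harmless, a contradiction.

By the claim and Lemma~\ref{lem:duality}, there is a probability vector $\sigma_i$ on $U$ such that the cost
$$c_i(T)=\sum_{(e,h)\in T}\frac{\sigma_i(e,h)}{b_h}$$
exceeds~1 for every set $T$ that is harmful to $i$.

\medskip\noindent\emph{The allocation.} Number the agents of the lemma by Lemma~\ref{lem:order}, with $\varepsilon=1$ and $\pi_i(e)=\sum_h\sigma_i(e,h)$, and serve them in this order. When the turn of agent $j$ comes, let $T$ be the set allocated so far. If $c_j(T)>1$, she \emph{fails} and gets $S_j=\emptyset$.

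Otherwise $T$ is harmless to her, and there is a random set $S$ as in (\ref{eq:harmless}). It satisfies $\E[c_i(S)]\le8q\langle\pi_i,x_j\rangle$ for every $i$, and hence $\E[\sum_{i>j}c_i(S)]\le8q$. She receives a set $S_j$ drawn from the distribution of $S$ conditioned on $\sum_{i>j}c_i(S)\le16q$. By Markov's inequality, this event has probability at least $\frac12$.

Fix an agent $i$, and for $j<i$ let $X_j=c_i(S_j)/(16q)$. Then $0\le X_j\le1$, and given any history before the turn of $j$, the expectation of $X_j$ is at most $\langle\pi_i,x_j\rangle$. As $\exp(z)\le1+2z$ on $[0,1]$,
$$\E\Bigl[\exp\Bigl(\sum_{j<i}X_j\Bigr)\Bigr]\le\prod_{j<i}\bigl(1+2\langle\pi_i,x_j\rangle\bigr)\le\exp(2).$$
Agent $i$ fails only if $\sum_{j<i}X_j>\frac1{16q}=\ln n+3$, which has probability less than $\frac1n$. So with positive probability no agent fails.
\end{proof}

\subsection{From fractional allocations to allocations}\label{sec:combine}

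We can now prove Theorem~\ref{thm:positive}.

\medskip
\begin{proof}
Ignore agents with $\tau_i=0$, and scale the other valuations so that $\tau_i=1$. Divide the agents into three groups, each with its own copies of the items.

\begin{enumerate}
\item The $(\frac15,\frac1{2n})$-sparse agents. By Lemma~\ref{lem:tiny}, one copy of the items suffices to give each of them value at least $\frac1{10}$.

\item The other $(\frac12,q)$-sparse agents. By Lemma~\ref{lem:middle}, $H$ copies suffice to give each of them value at least $\frac1{10}$.

\item The remaining agents. For such an agent $i$, apply Lemma~\ref{lem:duality} with $U=\{e:x_i(e)>0\}$ and $b=qx_i$ to the subsets of $U$ of value at least $\frac12$. With the resulting $\pi$, let $\lambda_i(e)=\pi(e)/x_i(e)$. Then $\E[\lambda_i(P_i)]=1$, and every $S\subseteq U$ with $\lambda_i(S)\le q$ has value less than $\frac12$.

Apply Lemma~\ref{lem:local}, with $\varepsilon=1$ and with $\lambda_{i,P}$ the restriction of $\lambda_i$ to $P$. Its condition holds for some $d=O(\log\frac1q)=O(\log\log n)$. Each agent loses from her bundle a set of value less than $\frac12$. By subadditivity she keeps value more than $\frac12$.
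\end{enumerate}

Altogether we used $1+H+d=O(\log\log n)$ copies, and each agent $i$ received only items with $x_i(e)>0$.
\end{proof}

It remains to deduce the upper bound on $g(n)$. Agents with $V_i\le\delta_i$ need nothing. For the others, apply Lemma~\ref{lem:split} with $\ell=1$ and $\tau_i=(V_i-\delta_i)/2$, and then Theorem~\ref{thm:positive}. Round the number of copies up to a power $D\ge2$ of~2, so that $D=O(\log\log n)$. Theorem~\ref{thm:feige} gives an allocation in which agent $i$ has value at least
$$\frac{V_i-\delta_i}{20D}-\frac{D-1}D\delta_i\ \ge\ \frac{V_i}{20D}-\delta_i.$$
This completes the proof of Theorem~\ref{thm:main}.

\subsection{Large items}\label{sec:large}

Here $g$ stands for $g(n)$, or for 34 if valuations are XOS. We first prove Lemma~\ref{lem:slack}.

\medskip
\begin{proof}
Call $e$ \emph{large} for $i$ if $v_i(e)\ge\tau_i/(4g)$. Consider the agents for whom $P_i$ contains a large item with probability at least $\frac23$. The numbers $3x_i(e)$ fractionally assign at least two large items to each of them, and use every item at most once. By integrality of bipartite matching, each of these agents can be given two large items, with no item used twice.

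For every other agent, condition $P_i$ on containing no large item. These conditioned bundles have load at most~1. So some allocation gives each of these agents value at least $\frac{\tau_i}g-\frac{\tau_i}{4g}$, from items that are not large for her.

The two allocations together form a 2-multi-allocation. Apply Theorem~\ref{thm:feige}, letting agents of the first kind value a set by its number of large items. Each of them keeps a large item. Each agent of the second kind keeps value at least $\frac12\cdot\frac{3\tau_i}{4g}-\frac12\cdot\frac{\tau_i}{4g}=\frac{\tau_i}{4g}$.
\end{proof}

For Corollary~\ref{cor:santa} we use the clustering argument of Bansal and Sviridenko~\cite{BS06}, which we include.

\medskip
\begin{proof}
Let $\tau$ be the value of the LP, and assume that $P_i\subseteq\Gamma_i$. Call $e$ \emph{large} if $v(e)\ge\tau/(4g)$, and \emph{small} otherwise. Replace every bundle that contains a large item by one such item. This gives a fractional matching between agents and large items. By shifting weight along cycles, which preserves the total at every vertex, make its support a forest.

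Root each tree at an agent, ignoring isolated items. At every item keep the edge to the parent and the heaviest edge to a child, and delete the other edges. Each deleted edge has weight at most $\frac12$. In each resulting component, only the top agent may have lost an edge, and all items have degree at most~2.

If a component has an item of degree~1, then rooting it at that item matches every agent to her parent. Otherwise, a component with agent set $C$ has $|C|-1$ items, and all of $C$ except for any one chosen agent can be matched to them. In this case the agents of $C$ receive large items with total probability at most $|C|-\frac12$. So their bundles of small items have total probability at least $\frac12$.

Replace each such $C$ by one agent with valuation $\max_{i\in C}v_i$ on the small items. This valuation is subadditive, and it is XOS if $v$ is. Give the new agent the bundles of small items of the members of $C$, with probabilities scaled down to total $\frac12$, and the empty bundle otherwise. By (\ref{eq:goal}), some allocation of the small items gives each new agent value at least $\frac\tau{2g}-\frac\tau{4g}=\frac\tau{4g}$. Pass her set to a member of $C$ who attains the maximum, and match the other members to large items. The integrality gap is thus at most $4g$.
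\end{proof}

\section{Extensions}

If one insists on keeping half of the value, as the multi-allocations of~\cite{SS25,LS26} do, then our construction forces more copies than Theorem~\ref{thm:main} suggests.

\begin{proposition}
Fix a positive integer $r$. For every sufficiently large $n$ there is a fractional allocation of load at most $\frac1r$ among at most $n$ subadditive agents, with $v_i(P_i)\ge1$ always, such that every $d$-multi-allocation that gives all agents value more than $\frac13$ has $d=\Omega(\log^*n)$.
\end{proposition}

\begin{proof}
Use Theorem~\ref{thm:negative} with $k=2$ and $t=K$, and divide the valuations by~3. For $k=2$, the proof of (\ref{eq:iterate}) is valid with $F(z)=2^{2^z}$. Hence $K(2,d,r)$, and also the bound $t^t$ on the number of agents, is at most a tower of twos of height $O(d)$.
\end{proof}

So for general fractional allocations, one cannot keep half of the value with asymptotically fewer copies than the $O(\log^*n)$ that~\cite{LS26} use for maximin shares. With XOS valuations, load $\frac1{16}$ and a single copy suffice, by Corollary~\ref{cor:xos}.

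\section{Discussion}

We have not determined the order of growth of $g(n)$. In Lemma~\ref{lem:middle}, an agent never gives up an item in favor of a later agent, and this is what produces the $\log\log n$ levels. Allowing such exchanges seems the natural way to improve the upper bound. It would be interesting to know whether $g(n)=\Theta(\alpha(n))$.

The agents in Theorem~\ref{thm:negative} have different valuations. So the theorem leaves open whether the integrality gap in Corollary~\ref{cor:santa} is constant for subadditive valuations. Finally, our upper bounds are existential. We do not know whether an allocation as in Theorem~\ref{thm:main} can be found in polynomial time with demand queries.

\end{document}
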